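\documentclass[leqno,11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bV}{\mathbf V}
\newcommand{\bj}{\mathbf j}

\begin{document}

\title{Ostwald ripening for the Cahn--Hilliard equation and its interior penalty approximations: convergence through topological changes and the Lifshitz--Slyozov--Wagner law}
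\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Lifshitz--Slyozov--Wagner (LSW) theory of Ostwald ripening from the three-dimensional Cahn--Hilliard equation, and from its fully discrete mixed interior penalty discontinuous Galerkin approximations. No symmetry is assumed, and the droplets are not constrained in shape or position. First, we solve the Hele-Shaw problem for $N$ nearly round, well separated droplets on any given time interval, through all extinctions of droplets. The estimates are independent of $N$ for systems up to the size of the screening length. Second, we prove that as $N\to\infty$ the size distribution converges to the unique solution of the LSW equation, or of its inhomogeneous version at the screening length. Third, we prove that the Cahn--Hilliard solutions and the numerical interfaces converge to this Hele-Shaw flow on the whole time interval, and not only up to the first singularity. The interface width is sent to zero before $N$ is sent to infinity.
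\end{abstract}

\section{Introduction}\label{sec1}
We consider the Cahn--Hilliard problem
\begin{equation}\label{CH}
u_t=\Delta w,\quad w=-\eps\Delta u+\frac1\eps f(u)\quad\text{in }\Omega\times(0,T),\qquad
\p_nu=\p_nw=0\quad\text{on }\p\Omega,
\end{equation}
in the cube $\Omega=(0,L)^3$, with $f=F'$ and $F(u)=\frac14(u^2-1)^2$. It dissipates the energy
\[
J_\eps(u)=\int_\Omega\Bigl(\frac\eps2|\nabla u|^2+\frac1\eps F(u)\Bigr)dx .
\]
Pego \cite{Pego} found formally that, as $\eps\to0$, the boundary $\Gamma_t$ of the phase $E(t)=\{u=1\}$ moves by the Hele-Shaw (Mullins--Sekerka) law
\begin{equation}\label{HS}
\begin{aligned}
\Delta w&=0\ \text{ in }\Omega\setminus\Gamma_t,&\qquad \p_nw&=0\ \text{ on }\p\Omega,\\
w&=\sigma\kappa\ \text{ on }\Gamma_t,&\qquad 2V&=\p_\nu w^{\rm out}-\p_\nu w^{\rm in}\ \text{ on }\Gamma_t .
\end{aligned}
\end{equation}
Here $\sigma=\int_{-1}^1\sqrt{F/2}\,ds$, $\nu$ is the outer normal of $E(t)$, $V$ is the normal velocity, and $\kappa$ is the sum of the principal curvatures, positive for balls.

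Alikakos, Bates and Chen \cite{ABC} justified this limit for as long as \eqref{HS} has a smooth solution. On that basis, convergence of numerical interfaces was proved by Feng and Prohl \cite{FP} for mixed finite elements, by Feng, Li and Xing \cite{FLX} for mixed interior penalty discontinuous Galerkin (MIP-DG) methods, and by Wu and Li \cite{WL} for the Morley element. These results use a spectrum estimate around a smooth interface, and they stop at the first singularity. Past singularities, Stoth \cite{Stoth} treated radial solutions, and Chen \cite{Chen} obtained subsequential limits in a class of varifold solutions for which uniqueness is not known. Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak--strong uniqueness, up to the first singularity, for the more restrictive solutions of Hensel and Stinson \cite{HS}.

Singularities are, however, essential to the main process that \eqref{CH} is used to describe. In Ostwald ripening, large droplets grow while small ones shrink and disappear, and every disappearance is a topological change. Lifshitz and Slyozov \cite{LS} and Wagner \cite{Wag} predicted that in a dilute mixture the number density $n(t,r)$ of droplets of radius $r$ solves
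\begin{equation}\label{LSW}
\p_tn+\p_r\Bigl(\frac{\theta r-2\sigma}{2r^2}\,n\Bigr)=0,\qquad
\theta(t)=2\sigma\,\frac{\int n\,dr}{\int rn\,dr}.
\end{equation}
Niethammer \cite{N99} derived this law from a reduced model in which the droplets are forced to be balls with fixed centers. For that model, Niethammer and Otto \cite{NO} showed that if the system is as large as the screening length, then $n$ and $\theta$ depend on position and
\begin{equation}\label{NOeq}
-\Delta\theta+4\pi\alpha\int(\theta r-2\sigma)\,n\,dr=0
\end{equation}
for a constant $\alpha>0$; see \cite{NV} for larger systems. The unconstrained flow \eqref{HS} was analyzed by Alikakos and Fusco \cite{AF}, see also \cite{AFK}. They followed a fixed number of small, nearly spherical particles through their extinctions, under a smallness condition that depends on the configuration. To our knowledge, \eqref{LSW} has not been derived from the unconstrained flow \eqref{HS} or from \eqref{CH}. Nor do we know of a nonsymmetric situation in which the limit of \eqref{CH}, or of a discretization of it, has been uniquely identified after a topological change.

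This paper proves three results, which together lead from \eqref{CH} to \eqref{LSW}. We measure length in units of the droplet size. Then $N$ droplets in $(0,L)^3$ form a system no larger than the screening length when $N/L$ is bounded.
\begin{itemize}
\item In this regime the flow \eqref{HS} exists on any given interval $[0,T]$, and its only singularities are extinctions of round droplets. The smallness condition and all estimates are independent of $N$ (Theorem \ref{thm:HS}).
\item If $N\to\infty$ and $N/L\to\alpha$, the size distribution converges to the unique solution of \eqref{LSW} when $\alpha=0$, and of its inhomogeneous version \eqref{NOeq} when $\alpha>0$ (Theorem \ref{thm:LSW}).
\item The solutions of \eqref{CH} converge to the Hele-Shaw flow through all extinctions. So do both schemes of \cite{FLX}, if the mesh size $h$ and time step $k$ satisfy $h+k=o(\eps^3)$ (Theorem \ref{thm:conv}).
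\end{itemize}
The resulting derivation of the LSW law is Corollary \ref{cor:main}. It is an iterated limit, and we give no quantitative relation between $\eps$ and $N$. Merging and pinching of interfaces are not treated; the first result shows that they do not occur in the regime considered.

There are two main difficulties. When $N/L$ is of order one the interaction of the droplets is not small, and the curvature is unbounded at each of the $N$ possible extinction times. We handle this by bounding the field felt by each droplet through a positivity argument, and by observing that a shrinking droplet damps its own shape perturbations on its own time scale. The second difficulty is that stability constants blow up at every extinction, so error estimates cannot be continued. We therefore pass to the limit first and identify the limit afterwards. The identification uses only two quantities, the phase and the energy, and both are continuous when a droplet disappears.

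Several ideas are borrowed. The description of a droplet by its center, radius and shape is that of \cite{AF}, and the uniqueness proof for the LSW equation is modeled on that of Niethammer and Pego \cite{NP}. The relative energy of section \ref{sec6}, with its splitting into times of large and small dissipation, comes from \cite{FHLS}. Since our limits are not known in advance to be solutions in the sense used there, we give a complete argument. For mean curvature flow, stability past a circular extinction was studied in \cite{FHMM}.

Section \ref{sec2} fixes the assumptions and recalls a compactness theorem. Section \ref{sec3} constructs the Hele-Shaw flow, and section \ref{sec4} derives the LSW law from it. Section \ref{sec5} analyzes the MIP-DG schemes. Section \ref{sec6} proves the convergence of the interfaces.

\section{Preliminaries}\label{sec2}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$. The perimeter of $E$ in $\Omega$ is $P(E)$, its reduced boundary is $\p^*E$, and $\Div_\Gamma$ is the tangential divergence. On the unit sphere $S^2$ we set $\|y\|_s^2=\sum_l(1+l)^{2s}\|y_l\|_{L^2}^2$, where $y_l$ is the component of $y$ of degree $l$ in spherical harmonics.

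\begin{definition}\label{def:flow}
A family of nonempty open sets $E(t)\Subset\Omega$, $0\le t\le T$, is a \emph{ripening flow} if the following hold.
\begin{itemize}
\item[(a)] The maps $t\mapsto\chi_{E(t)}\in L^1(\Omega)$ and $t\mapsto P(E(t))$ are continuous.
\item[(b)] The interval $[0,T)$ is a finite union of intervals $[t',t'')$ on each of which $E(t)$ is a finite union of topological balls with disjoint closures. Their boundaries are parametrized by embeddings of $S^2$ of class $C^0_tC^5_x\cap C^1_tC^3_x$ and solve \eqref{HS}.
\end{itemize}
\end{definition}
For a ripening flow, $u=2\chi_E-1$ satisfies $u_t=\Delta w$ weakly, and $|E(t)|$ is constant.

A \emph{droplet} with center $x$, radius $r$ and shape $y$ is the region enclosed by
\begin{equation}\label{drop}
X(\omega)=x+r(1+y(\omega))\,\omega,\qquad\omega\in S^2,
\end{equation}
where $y\in H^8(S^2)$ is small and has no components of degree $0$ or $1$.

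\medskip\noindent{\bf General Assumption} (GA). For a fixed constant $A\ge1$, the initial set $E_0$ is a union of $N$ droplets $(a_i,r_i^0,y_i^0)$ such that
\begin{itemize}
\item[(1)] $N\le AL$;
\item[(2)] the centers $a_i$ are at distance at least $\ell:=L/(AN^{1/3})$ from each other and from $\p\Omega$;
\item[(3)] $0<r_i^0\le1$ and $\sum_i(r_i^0)^3\ge N/A$.
\end{itemize}
The small parameter is
\[
\eta:=\ell^{-1}+\max_i\|y_i^0\|_8 .
\]
By (1), $\ell\ge A^{-4/3}L^{2/3}$. The radii need not be distinct or bounded below.

Let $G$ be the Neumann Green function, with mean zero, of the unit cube $Q$. That of $\Omega$ is $G_L(x,x')=L^{-1}G(x/L,x'/L)$. By reflection, $G_L$ is a sum of eight periodic Green functions. Hence $G_L\ge-C/L$, and its derivatives of order $n\ge0$ are bounded by $C_n|x-x'|^{-1-n}$. At distance at least $\ell/2$ from $\p\Omega$, those of $G_L-(4\pi|x-x'|)^{-1}$ are bounded by $C_n\ell^{-1-n}$.

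Put $G_{ij}=G_L(a_i,a_j)$ for $i\ne j$ and $G_{ii}=0$. The $n$th nearest neighbor of $a_i$ is at distance at least $c\ell n^{1/3}$. Therefore, with $C=C(A)$,
\begin{equation}\label{sums}
\sum_j|G_{ij}|\le C,\qquad
\sum_jG_{ij}^2+\sum_{j\ne i}|a_i-a_j|^{-2}\le\frac{CN}{L^2}\le C\min\Bigl\{\frac1N,\frac1\ell\Bigr\}.
\end{equation}

The last preliminary is Tonegawa's compactness theorem \cite{Ton} for $n=3$ and $p=2$; see also \cite[section 3]{RT}. We extend functions on $\Omega$ by even reflection to the torus $\mathbb T=(\mathbb R/2L\mathbb Z)^3$, so that only interior results are needed.

\begin{lemma}\label{lem:Ton}
Let $\eps_j\to0$, let $u_j\in H^2(\Omega)$ satisfy $\p_nu_j=0$, and put $w_j=-\eps_j\Delta u_j+\eps_j^{-1}f(u_j)$. Suppose that $J_{\eps_j}(u_j)+\|w_j\|_{H^1}\le\Lambda$. Then, along a subsequence, $u_j\to u=2\chi_E-1$ in $L^2$, $w_j\rightharpoonup w$ in $H^1$, and the energy densities converge to $2\sigma\|\bV\|$ for an integral $2$-varifold $\bV$ on $\mathbb T$. Moreover:
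\begin{itemize}
\item[(i)] $\|\bV\|\ge\cH^2\llcorner\p^*E$, and $u_j\to\pm1$ locally uniformly off $\operatorname{spt}\|\bV\|$;
\item[(ii)] $2\sigma\,\delta\bV(Y)=\int u\Div(wY)\,dx$ for all $C^1$ vector fields $Y$, and the mean curvature satisfies $|H|\le|w|/\sigma$ almost everywhere for $\|\bV\|$;
\item[(iii)] $\|H\|_{L^4(\|\bV\|)}\le C(\Lambda,L)$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $z=(|u_j|-1)_+$ satisfies $-\eps_j^2\Delta z+2z\le\eps_j|w_j|$, so $z\le C\eps_j^{1/2}\|w_j\|_{L^6}$. Thus $u_j$ is bounded, $u_j\in H^3(\mathbb T)$, and \cite{Ton} gives everything up to (ii).

We recall why the constant in (iii) is uniform (cf.\ \cite{Sch}). For $Y$ equal to the position field cut off at radius $\rho$, (ii) gives $|\delta\bV(Y)|\le C\rho^{5/2}\|w\|_{H^1}$. The monotonicity formula then yields $\|\bV\|(B_\rho)\le C(\Lambda,L)\rho^2$ for all balls. The trace inequality \cite[Theorem 5.12.4]{Zie}, applied to $|w|^4$, proves (iii).
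\end{proof}

\section{The Hele-Shaw flow of many droplets}\label{sec3}
In this section $C$ and $c$ depend only on $A$. Constants $C_*$ and $c_*$ may also depend on an upper bound $R_*\ge1$ for the radii, which will be chosen in terms of $A$ and $T$. None of them depends on $N$ or $L$.

\subsection{Formulation of the droplet equations}
Let $\Lambda_0$, $M$ and $K$ be the operators on $S^2$ that multiply harmonics of degree $l$ by $2l+1$, $(l-1)(l+2)$ and $l-1$, respectively. Let $\kappa(y)$ be the curvature of the surface $(1+y)\omega$, and let $S_y$ be its single layer operator with kernel $(4\pi|x-x'|)^{-1}$, both pulled back to $S^2$. Set
\[
\beta_y=\Bigl(1+\frac{|\nabla y|^2}{(1+y)^2}\Bigr)^{1/2},\qquad
\Lambda_y=\beta_yS_y^{-1},\qquad
\cN(y)=\Lambda_y(\kappa(y)-2)-\Lambda_0My .
\]

\begin{lemma}\label{lem:ops}
On a neighborhood of $0$ in $H^8(S^2)$, the map $y\mapsto\Lambda_y\in\mathcal L(H^s,H^{s-1})$ is analytic for $2\le s\le8$, and
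\begin{gather}
\|\Lambda_y1-1-Ky\|_7+\|\cN(y)\|_5\le C\|y\|_8^2,\label{quad}\\
\|\cN(y)-\cN(z)\|_{13/2}\le C(\|y\|_8+\|z\|_8)\|y-z\|_{19/2}+C(\|y\|_{19/2}+\|z\|_{19/2})\|y-z\|_8 .\label{tame}
\end{gather}
\end{lemma}
\begin{proof}
We have $S_y^{-1}g=\p_\nu g^{\rm in}-\p_\nu g^{\rm out}$, where $g^{\rm in}$ and $g^{\rm out}$ are the interior and the decaying exterior harmonic extensions of $g$. For $y=0$ this is $\Lambda_0g$. Extend $y$ linearly to $\tilde y\in H^{17/2}(\mathbb R^3)$ supported in $\{\frac12<|x|<2\}$, and pull back the two Dirichlet problems by $x\mapsto(1+\tilde y)x$. The coefficients differ from the identity by analytic functions of $y$ with values in the algebra $H^{15/2}$. A Neumann series gives the analyticity of $\Lambda_y$.

If $y$ has degree $l$, the exterior extension of $1$ is $|x|^{-1}+y|x|^{-l-1}$ to first order. Its inward normal derivative on the surface is $1-2y+(l+1)y$. So the derivative of $\Lambda_y1$ at $y=0$ is $K$.

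Finally, $\kappa(y)$ is affine in $\nabla^2y$ with coefficients that are smooth in $(y,\nabla y)$, and its derivative at $0$ is $-\Delta_{S^2}-2=M$. This gives \eqref{quad}. Since $H^8\subset C^2$, Moser's inequalities give the bound \eqref{tame} for $\kappa(y)-2-My$ in the $H^{15/2}$ norm. The case $s=15/2$ of the first assertion then gives \eqref{tame}.
\end{proof}

Consider droplets $(x_i,r_i,y_i)$, indexed by a subset of $\{1,\dots,N\}$, with total volume $|E_0|$ and with
\begin{equation}\label{boot}
r_i\le R_*,\qquad|x_i-a_i|\le1,\qquad\delta:=\eta+\max_i\|y_i\|_8\le\delta_* .
\end{equation}
The number $\delta_*$ will be small in terms of $A$ and $R_*$. The boundary $\Gamma_i$ of the $i$th droplet lies in $B_i=B(a_i,2R_*+1)$, which is much smaller than $B(a_i,\ell/2)$. Let $v_i$ be the volume of the droplet, so $v_i=\frac{4\pi}3r_i^3(1+O(\delta))$. For an absent droplet we put $v_i=r_i=0$.

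Define $w$ and $V$ by \eqref{HS}, and let $\mu_i=2V\cH^2\llcorner\Gamma_i$ and $I_i=\mu_i(\Gamma_i)$. Then $\sum_iI_i=0$, and $I_i=2\dot v_i$ along the flow. If $\theta_0$ is the mean value of $w$, then
\begin{equation}\label{rep}
w=\theta_0-\sum_j\int G_L(\cdot,x')\,d\mu_j(x').
\end{equation}
The field acting on the $i$th droplet is
\[
\Phi_i=w+\int\frac{d\mu_i(x')}{4\pi|\cdot-x'|},\qquad\theta_i=\Phi_i(a_i).
\]
It is harmonic near the closed ball $\overline B(a_i,\ell/2)$. Dropping the index $i$, the condition $w=\sigma\kappa$ becomes, after scaling,
\begin{equation}\label{vel}
2r^2\beta_yV=\Lambda_y\bigl(r\Phi\circ X-\sigma\kappa(y)\bigr).
\end{equation}
Put $p=r^2\dot r$, $b=r^2\dot x$ and $p_0=\frac12(r\theta-2\sigma)$. Since $\beta_yV=\dot X\cdot(\omega-\nabla y/(1+y))$, the flow \eqref{HS} is equivalent to
\begin{gather}
r^3\p_ty+p(1+y)+b\cdot\Bigl(\omega-\frac{\nabla y}{1+y}\Bigr)=p_0(1+Ky)-\frac\sigma2\Lambda_0My+\cQ,\label{shape}\\
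\cQ=p_0(\Lambda_y1-1-Ky)-\frac\sigma2\cN(y)+\frac r2\Lambda_y\bigl((\Phi-\theta)\circ X\bigr).\notag
\end{gather}
The components of \eqref{shape} of degrees $0$ and $1$ form a linear system for $(p,b)$, which is invertible for small $y$. The remaining components govern $y$.

\begin{lemma}\label{lem:local}
If $\delta_*$ is small, every configuration satisfying \eqref{boot} is the initial value of a unique solution on some interval $[0,\tau]$, with $x_i,r_i\in C^1$ and
\[
y_i\in C([0,\tau];H^8)\cap L^2(0,\tau;H^{19/2})\cap C^1([0,\tau];H^5).
\]
\end{lemma}
\begin{proof}
This is the local theory of \cite{ES} in a simple special case. Pull back the Dirichlet problem for $w$ by diffeomorphisms that equal the identity away from the interfaces. This shows that, near $\p B(a_i,\ell/2)$, $w$ is a locally Lipschitz function of $(x_j,r_j,y_j)_j$, with $y_j$ measured in $H^8$. By Green's formula on that sphere, so is $\Phi_i\in C^{10}(\overline B_i)$.

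Let $\Pi$ be the projection onto degrees $l\ge2$. After elimination of $(p,b)$, the system reads
\[
\p_ty_i+\frac{\sigma}{2r_i^3}\Lambda_0My_i=-\frac{\sigma}{2r_i^3}\Pi\cN(y_i)+\mathcal A_i,\qquad(\dot x_i,\dot r_i)=\mathcal B_i,
\]
where $\mathcal A_i\in H^{13/2}$ and $\mathcal B_i\in\mathbb R^4$ are locally Lipschitz functions of the configuration. The operator $\Lambda_0M$ is positive and of order three on the range of $\Pi$. So the linear equation with $r_i$ frozen maps data in $H^8\times L^2H^{13/2}$ boundedly to $CH^8\cap L^2H^{19/2}$. By \eqref{tame}, the usual iteration is a contraction in this space if $\delta_*$ and then $\tau$ are small. The equation gives $\p_ty_i\in CH^5$.
\end{proof}

\subsection{A bound for the mean field}
The interaction matrix $(G_{ij})$ is bounded but not small, so the next estimate is not perturbative.

\begin{proposition}\label{prop:field}
Assume (GA) and \eqref{boot}, and let $R=\max_ir_i$. If $\delta_*$ is small in terms of $A$ and $R_*$, then for all droplets present
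\begin{gather}
|\theta_i|\le CR^2,\qquad|\theta_0|\le C_*,\qquad\|\Phi_i-\theta_i\|_{C^9(B_i)}\le C_*\eta,\label{field1}\\
\Bigl|\theta_i-\theta_0+\sum_jG_{ij}I_j\Bigr|+\bigl|I_i-4\pi(r_i\theta_i-2\sigma)\bigr|\le C_*\delta .\label{field2}
\end{gather}
The constant $C$ does not depend on $R_*$.
\end{proposition}
\begin{proof}
{\em Step 1: the algebraic relations.} Let $\Theta=\max_{i\ge1}|\theta_i|$ and $m=\max_i|\mu_i|(\Gamma_i)$. By \eqref{rep}, \eqref{sums} and the bounds on $G_L$,
\[
\|\Phi_i-\theta_i\|_{C^9(B_i)}+\Bigl|\theta_i-\theta_0+\sum_jG_{ij}I_j\Bigr|\le C_*m\eta .
\]
The area element of $\Gamma_i$ is $r^2(1+y)^2\beta_y\,d\omega$. Thus \eqref{vel} and Lemma \ref{lem:ops} give $m\le C_*(1+\Theta+m\eta)$, and hence $m\le C_*(1+\Theta)$. Integrating \eqref{vel} shows that the left side of \eqref{field2} is at most
\[
e:=C_*\delta(1+\Theta).
\]

{\em Step 2: positivity.} The droplets have positive curvature, so $w\ge0$ by the maximum principle. Averaging $\Phi_i$ over $\p B(a_i,\ell/2)$ gives $\theta_i\ge I_i/(2\pi\ell)$. After enlarging $C_*$, we have $\theta_i\ge-e$ and $r_i\theta_i\ge-e$. Consequently $I_i\ge-C(1+e)$. Since $\sum_iI_i=0$, it follows that
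\begin{equation}\label{l1}
\sum_i|I_i|\le CN(1+e),\qquad\sum_ir_i\theta_i\le CN(1+e).
\end{equation}
Now use $G_{ij}\ge-C/L$, \eqref{sums} and $N\le AL$:
\[
-\sum_jG_{ij}I_j\le\sum_j(G_{ij})_+(I_j)_-+\frac CL\sum_j|I_j|\le C(1+e).
\]
Therefore
\begin{equation}\label{twosided}
-e\le\theta_i\le\theta_0+C(1+e).
\end{equation}

{\em Step 3: the constant $\theta_0$.} The volume constraint gives $cN\le\sum_ir_i^3\le CN$. Hence $R\ge c$, $cN/R^2\le\sum_ir_i\le CN$ and $\sum_ir_i^2\le CN$. By the Cauchy--Schwarz inequality and \eqref{sums}, $\sum_ir_i|G_{ij}|\le C$ for every $j$. Multiply the relation for $\theta_i$ in Step 1 by $r_i$, sum over $i$, and use \eqref{l1}:
\[
\theta_0\sum_ir_i\le\sum_ir_i\theta_i+\sum_j|I_j|\sum_ir_i|G_{ij}|+CNe\le CN(1+e).
\]
So $\theta_0\le CR^2(1+e)$, and \eqref{twosided} gives $\Theta\le CR^2(1+C_*\delta(1+\Theta))$. For small $\delta_*$ this implies $\Theta\le CR^2$, with $C$ independent of $R_*$. The other assertions follow from Step 1 and \eqref{twosided}.
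\end{proof}

\subsection{Existence through all extinctions}
Let $\rho(v)=(3v_+/4\pi)^{1/3}$ be the radius of a ball of volume $v_+=\max\{v,0\}$.

\begin{theorem}\label{thm:HS}
Given $A$ and $T$, there are constants $\eta_0>0$ and $C_*$, independent of $N$ and $L$, with the following property. If (GA) holds and $\eta\le\eta_0$, then there is a ripening flow on $[0,T]$ starting from $E_0$. It consists of droplets $(x_i(t),r_i(t),y_i(t))$, each of which either survives until time $T$ or disappears at a time $T_i$, with $r_i\to0$ and $\|y_i\|_8\to0$ as $t\uparrow T_i$. While the $i$th droplet is present,
\begin{gather}
r_i+|\theta_i|+|\theta_0|\le C_*,\qquad\|y_i\|_8+|x_i-a_i|\le C_*\eta,\label{main1}\\
\bigl|\dot v_i-2\pi(\theta_i\rho(v_i)-2\sigma)\bigr|+\Bigl|\theta_i-\theta_0+2\sum_jG_{ij}\dot v_j\Bigr|\le C_*\eta .\label{main2}
\end{gather}
\end{theorem}
\begin{proof}
In Steps 1--3 we consider a solution on a subinterval $[0,t^*)$ of $[0,T]$ on which \eqref{boot} holds. It may already have passed finitely many extinctions.

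{\em Step 1: the radii.} Proposition \ref{prop:field} gives $\dot v_i\le CR^3\le C\max_jv_j$. Hence $R^3\le C_1e^{C_1t}$, with $C_1$ depending only on $A$. We now fix $R_*=1+2(C_1e^{C_1T})^{1/3}$, so that $r_i\le R_*/2$.

By \eqref{field1} and \eqref{field2}, $|\dot v_i|\le C_*$, and $\dot v_i\le-\sigma$ whenever $v_i\le c_*$. A small droplet therefore keeps shrinking at a definite rate, and
\begin{equation}\label{int}
\int r_i^{-2}\,dt\le C_*,
\end{equation}
the integral being taken over the lifetime of the droplet.

{\em Step 2: the shapes.} By Lemma \ref{lem:ops} and \eqref{field1},
\[
\|\cQ\|_0\le C_*(\|y\|_8^2+\eta r),\qquad\|\cQ\|_{13/2}\le C_*(\|y\|_8\|y\|_{19/2}+\eta r).
\]
The terms $y$, $Ky$ and $\Lambda_0My$ have no components of degree $0$ or $1$. These components of \eqref{shape} therefore give
\begin{equation}\label{pb}
|p-p_0|+|b|\le C_*(\|y\|_8^2+\eta r).
\end{equation}
The other components read
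\[
r^3\p_ty_l=-\lambda_ly_l+\cQ'_l,\qquad\lambda_l=\frac\sigma2(2l+1)(l-1)(l+2)-p_0(l-2),\quad l\ge2,
\]
where $\cQ'$ obeys the same $H^{13/2}$ bound as $\cQ$.

If $p_0\le\sigma$, then $\lambda_l\ge cl^3$ for all $l\ge2$. If $p_0>\sigma$, some modes may be unstable; this is the Mullins--Sekerka instability of a growing droplet. But then $r\theta>4\sigma$, so $r\ge c_*$. In both cases
\[
\lambda_l\ge cl^3-C_*r^3 .
\]
Take the $H^8$ inner product with $y$, and absorb $C_*\|y\|_8\|y\|_{19/2}^2$ by choosing $\delta_*$ small. This gives
\begin{equation}\label{energy}
r^3\frac d{dt}\|y\|_8^2+c\|y\|_{19/2}^2\le C_*r^3\|y\|_8^2+C_*\eta^2r^2 .
\end{equation}
In particular, $\frac d{dt}\|y\|_8^2\le C_*\|y\|_8^2$ whenever $\|y\|_8^2\ge c^{-1}C_*R_*^2\eta^2$. Hence $\|y_i\|_8\le C_*\eta$ on $[0,t^*)$, however small the radius becomes.

{\em Step 3: the centers.} By \eqref{pb}, $|\dot x_i|\le C_*\eta r_i^{-2}$. So \eqref{int} gives $|x_i-a_i|\le C_*\eta$.

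{\em Step 4: continuation.} Choose $\eta_0$ so small that Steps 1--3 improve all three bounds in \eqref{boot} by a factor of two. The volumes are Lipschitz in time, so they have limits at $t^*$.

If $v_i(t^*)>0$, then \eqref{energy} and \eqref{shape} give $y_i\in L^2H^{19/2}\cap H^1H^{13/2}$ near $t^*$. Thus $(x_i,r_i,y_i)$ converges in $\mathbb R^4\times H^8$.

If $v_i(t^*)=0$, the area of the droplet tends to zero. Also $r_i^3\le C_*(t^*-t)$, so the time variable $\int r_i^{-3}dt$ tends to infinity. Written in this variable, \eqref{energy} shows that $\|y_i\|_8\to0$.

We delete the droplets of the second kind and apply Lemma \ref{lem:local} to the others. These have total volume $|E_0|$, so at least one is left. The phase and the perimeter are continuous at $t^*$. Deletions occur at most $N-1$ times, so the solution reaches time $T$. Since $H^8\subset C^5$ and $H^5\subset C^3$, it is a ripening flow. Finally, \eqref{main2} is \eqref{field2} with $\delta\le C_*\eta$.
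\end{proof}

\section{The Lifshitz--Slyozov--Wagner limit}\label{sec4}
We formulate the limit problem along characteristics. Let $\alpha\ge0$, and let $\nu_0$ be a probability measure on $D=\overline Q\times[0,5]$. Assume that its first marginal has a bounded density and that $\int v\,d\nu_0>0$. For $\theta\in L^\infty(0,T;W^{1,\infty}(Q))$, define $\cV(t;x,v)$ by
\begin{equation}\label{char}
\p_t\cV=2\pi\bigl(\theta(t,x)\rho(\cV)-2\sigma\bigr),\qquad\cV(0)=v .
\end{equation}
Negative values of $\cV$ represent droplets that have disappeared.

Any solution of \eqref{char} is bounded and Lipschitz in $t$, and it decreases at a definite rate when it is small. Writing $\pi(v)=v^{-2/3}$ for $v>0$ and $\pi(v)=0$ otherwise, we have, for every time interval $I$,
\begin{equation}\label{third}
\int_I\pi(\cV)\,dt\le C|I|^{1/3},\qquad|\rho(v)-\rho(\tilde v)|\le C\bigl(\pi(v)+\pi(\tilde v)\bigr)|v-\tilde v| .
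\end{equation}
By Gronwall's lemma, $\cV$ is unique and depends continuously on $(x,v)$.

Let $\nu_t$ be the image of $\nu_0$ under $(x,v)\mapsto(x,\cV_+(t;x,v))$, and let $m_t$ be the first marginal of $v\nu_t$. We call $(\theta,\nu)$ a \emph{solution of the LSW problem} if, for every $t$ and some constant $c(t)$,
\begin{equation}\label{LSWint}
m_t(\overline Q)=m_0(\overline Q),\qquad\int_0^t\theta(s,x)\,ds=c(t)-2\alpha\int G(x,x')\,d(m_t-m_0)(x').
\end{equation}
In the variable $r=\rho(v)$, \eqref{char} is the characteristic equation of \eqref{LSW}. If $\alpha=0$, then $\theta$ is independent of $x$, and differentiating the first condition in \eqref{LSWint} gives the formula for $\theta$ in \eqref{LSW}. If $\alpha>0$, differentiating the second gives \eqref{NOeq} with Neumann boundary conditions.

\begin{lemma}\label{lem:uniq}
The LSW problem has at most one solution.
\end{lemma}
\begin{proof}
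Suppose that two solutions $\theta,\tilde\theta$ agree up to time $t_0$. Put
\[
\Xi=\int_{t_0}^t(\theta-\tilde\theta)\,ds,\qquad\zeta=\cV-\tilde\cV,\qquad
\mathcal M=\sup_{t_0\le t\le t_0+\tau}\bigl(\|\Xi\|_\infty+\|\zeta\|_\infty\bigr).
\]
Subtract the two equations \eqref{char}, and integrate the term $(\theta-\tilde\theta)\rho(\cV)$ by parts in time. Since $|\p_t\rho(\cV)|\le C\pi(\cV)$, \eqref{third} gives
\begin{equation}\label{zeta}
\zeta=2\pi\rho(\cV)\,\Xi+q,\qquad\|q\|_\infty\le C\tau^{1/3}\mathcal M .
\end{equation}

Fix $t$, and let $\langle\cdot\rangle$ denote integration against $\nu_0$. Write $z:=\cV_+-\tilde\cV_+=\gamma\zeta$ with $0\le\gamma\le1$. As $\cV$ and $\tilde\cV$ are bounded, we can take $\gamma\ge c\cV_+$. Then $d:=2\pi\gamma\rho(\cV)$ is bounded, and $\langle d\rangle\ge c>0$ by conservation of volume. From \eqref{LSWint} and \eqref{zeta},
\[
z=d\,\Xi+\gamma q,\qquad\langle z\rangle=0,\qquad\Xi=c_0-2\alpha\mathcal Gz,\qquad\mathcal Gz(x):=\langle G(x,\cdot)z\rangle,
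\]
with a constant $c_0$.

The kernel $G$ is positive semidefinite, so $\langle\Xi z\rangle\le0$. This gives $\langle d\,\Xi^2\rangle\le\|q\|_\infty\|\Xi\|_\infty$, and hence
\[
\langle z^2\rangle\le C\|q\|_\infty\|\Xi\|_\infty+C\|q\|_\infty^2 .
\]
Since $G(x,\cdot)$ is bounded in $L^2(Q)$ and the marginal of $\nu_0$ has a bounded density, $\|\mathcal Gz\|_\infty\le C\langle z^2\rangle^{1/2}$. The condition $\langle z\rangle=0$ then gives $|c_0|\le C\langle z^2\rangle^{1/2}+C\|q\|_\infty$. Together these estimates yield $\|\Xi\|_\infty\le C\|q\|_\infty$.

By \eqref{zeta}, $\mathcal M\le C\tau^{1/3}\mathcal M$. So $\mathcal M=0$ for a small $\tau$ that is independent of $t_0$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:LSW}
Consider a sequence of initial sets satisfying (GA) with the same $A$, such that $N\to\infty$, $N/L\to\alpha$ and $\max_i\|y_i^0\|_8\to0$. For the flows of Theorem \ref{thm:HS}, define
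\[
\nu_t^N=\frac1N\sum_{i=1}^N\delta_{(a_i/L,\,v_i(t))},
\]
and suppose that $\nu_0^N\rightharpoonup\nu_0$. Then the LSW problem has a unique solution $(\theta,\nu)$, and $\nu_t^N\rightharpoonup\nu_t$ uniformly for $t\in[0,T]$. Moreover, every individual droplet follows its characteristic:
\begin{equation}\label{indiv}
\max_i\sup_{t\le T}\bigl|v_i(t)-\cV_+(t;a_i/L,v_i(0))\bigr|\to0 .
\end{equation}
\end{theorem}
\begin{proof}
The hypotheses imply $\eta\to0$, so Theorem \ref{thm:HS} applies for large $N$. The balls $b_i=B(a_i/L,\ell/3L)\subset Q$ are disjoint, and their volume is $c/N$. Hence $\nu_0$ has the properties required above. Define
\[
g^N=\sum_j\frac{2\dot v_j}{N|b_j|}\chi_{b_j},\qquad
\theta^N(t,x)=\theta_0(t)-\frac NL\int_QG(x,x')g^N(t,x')\,dx'.
\]
By \eqref{main1} and \eqref{main2}, $g^N$ is uniformly bounded. So $\theta^N$ is bounded in $L^\infty(0,T;W^{1,\infty}(Q))$. By \eqref{main2} and \eqref{sums},
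\[
|\theta_i(t)-\theta^N(t,a_i/L)|\le C_*(\eta+N^{-1/3})
\]
for every droplet present. Pass to a subsequence with $\theta^N\to\theta$ weakly-$*$. Because of the Lipschitz bound, $\theta^N(\cdot,x^N)\to\theta(\cdot,x)$ weakly-$*$ in $L^\infty(0,T)$ whenever $x^N\to x$.

Let $\cV_i=v_i$ before $T_i$ and $\cV_i=-4\pi\sigma(t-T_i)$ afterwards. Then, uniformly in $i$ and $t$,
\[
\dot\cV_i=2\pi\bigl(\theta^N(t,a_i/L)\rho(\cV_i)-2\sigma\bigr)+o(1).
\]
Choose any indices $i=i(N)$ such that $(a_i/L,v_i(0))\to(x,v)$. The functions $\cV_i$ are equi-Lipschitz, and every uniform limit of them solves \eqref{char}. By uniqueness and continuous dependence for \eqref{char}, we obtain \eqref{indiv}. Hence $\nu^N_t\rightharpoonup\nu_t$ uniformly in $t$.

It follows that $\int_0^tg^N\,ds\rightharpoonup2(m_t-m_0)$. Integrating the definition of $\theta^N$ in time and using conservation of volume, we get \eqref{LSWint}. By Lemma \ref{lem:uniq}, the whole sequence converges.
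\end{proof}

\section{Fully discrete MIP-DG approximations}\label{sec5}
In this section and in the proof of Theorem \ref{thm:conv}, $L$ and the limiting flow are fixed, and constants may depend on them.

\subsection{Formulation and discrete energy law}
Let $V_h$ be the space of discontinuous piecewise polynomials of a fixed degree at least one on a quasi-uniform conforming tetrahedral mesh of $\Omega$. Summing over the interior faces $e$, let
\[
a_h(u,v)=(\nabla_hu,\nabla_hv)-\sum_e\int_e\Bigl(\{\p_nu\}[v]+\{\p_nv\}[u]-\frac{\sigma_e^0}{h_e}[u][v]\Bigr)ds .
\]
The penalty parameters $\sigma_e^0$ are bounded and sufficiently large, and $\tn v^2=a_h(v,v)$. The schemes of \cite{FLX} determine $(U^m,W^m)\in V_h\times V_h$ by
\begin{equation}\label{scheme}
\begin{aligned}
(U^m-U^{m-1},v)+k\,a_h(W^m,v)&=0,\\
\eps\,a_h(U^m,v)+\eps^{-1}(f(U^m),v)&=(Z^m,v)
\end{aligned}\qquad\text{for all }v\in V_h .
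\end{equation}
Here $Z^m=W^m$ for the fully implicit scheme, and $Z^m=W^m-(U^m-U^{m-1})/\eps$ for the energy-splitting scheme. We assume throughout that
\begin{equation}\label{mesh}
h+k=o(\eps^3).
\end{equation}
Both schemes are then uniquely solvable \cite{FLX}, and they conserve $\int U^m$.

Let $\hat v$ be the continuous function obtained from $v\in V_h$ by averaging nodal values, and let $\Pi_h$ be the continuous piecewise linear interpolant. We use the following standard facts \cite{KP,Riv}, for $v\in V_h$ and $z\in H^2(\Omega)$:
\begin{equation}\label{DG}
\begin{gathered}
h^{-1}\|v-\hat v\|+\|\nabla\hat v\|\le C\tn v,\qquad
h^{1/2}\|v\|_{L^\infty}\le C\|v\|_{L^6}\le C(\|v\|+\tn v),\\
|a_h(z-\Pi_hz,v)|\le Ch\|z\|_{H^2}\tn v,\qquad a_h(z,v)=-(\Delta z,v)\ \text{ if }\p_nz=0 .
\end{gathered}
\end{equation}

Put $E_h(U)=\frac\eps2\tn U^2+\eps^{-1}\int F(U)$ and $D^m=U^m-U^{m-1}$. Test the two equations in \eqref{scheme} with $W^m$ and $D^m$, respectively. Since $F''\ge-1$, both schemes satisfy
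\[
E_h(U^m)-E_h(U^{m-1})+k\tn{W^m}^2+\frac\eps2\tn{D^m}^2\le\frac1{2\eps}\|D^m\|^2 .
\]
The first equation gives $\|D^m\|^2\le k\tn{W^m}\,\tn{D^m}$. By Young's inequality,
\begin{equation}\label{law}
E_h(U^n)+\Bigl(1-\frac k{4\eps^3}\Bigr)k\sum_{m\le n}\tn{W^m}^2+\frac\eps4\sum_{m\le n}\tn{D^m}^2\le E_h(U^0).
\end{equation}
The difference $Z^m-W^m$ has mean zero. If $E_h(U^0)$ is bounded, \eqref{law} gives
\begin{equation}\label{ZW}
k\sum_m\tn{Z^m-W^m}^2\le Ck\eps^{-3}\to0 .
\end{equation}

\subsection{Reconstruction of an exact phase field}
The next lemma, a nonlinear form of elliptic reconstruction \cite{MN}, makes Lemma \ref{lem:Ton} applicable to the discrete solution. It replaces the discrete spectrum estimate of \cite{FLX}.

\begin{lemma}\label{lem:rec}
Let $U,Z\in V_h$ satisfy the second equation of \eqref{scheme}, with $E_h(U)\le C$. Then $|\int Z|\le C\eps^{-1/2}$. If also $\tn Z\le\eps^{-1/2}$, there is $\tilde u\in H^2(\Omega)$ with $\p_n\tilde u=0$ such that, with $\tilde w=-\eps\Delta\tilde u+\eps^{-1}f(\tilde u)$,
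\[
\|\tilde u-\hat U\|_{L^\infty}+\|\tilde w-\hat Z\|_{H^1}+|J_\eps(\tilde u)-E_h(U)|=o(1)
\]
as $\eps\to0$, uniformly in $U$ and $Z$.
\end{lemma}
\begin{proof}
Taking $v=1$ gives $|\int Z|\le\eps^{-1}\|U^2-1\|\,\|U\|\le C\eps^{-1/2}$. Let $\tilde u$ solve the monotone Neumann problem
\[
-\eps^2\Delta\tilde u+\tilde u^3+\tilde u=\eps\hat Z+2\hat U .
\]
Then $\tilde w-\hat Z=2(\hat U-\tilde u)/\eps$. The right side has $H^1$ norm at most $C\eps^{-1/2}$. Testing with $\tilde u$ and $-\Delta\tilde u$, and then using Agmon's inequality, we get
\[
\|\tilde u\|_{H^1}\le C\eps^{-1/2},\qquad\|\tilde u\|_{H^2}\le C\eps^{-3/2},\qquad\|\tilde u\|_{L^\infty}^2\le C\eps^{-2}.
\]

The function $U$ solves the discrete version of the same problem with right side $\eps Z+2U$. Put $z=\Pi_h\tilde u$ and $e=z-U$. Monotonicity of the cubic term gives
\[
\eps^2\tn e^2+\|e\|^2\le\eps^2a_h(z-\tilde u,e)+(z^3-\tilde u^3+z-\tilde u,e)+\bigl(\eps(\hat Z-Z)+2(\hat U-U),e\bigr).
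\]
The first term on the right is at most $Ch\eps^{1/2}\tn e$. Next,
\[
\|z^3-\tilde u^3+z-\tilde u\|\le Ch^2\eps^{-7/2}\le Ch\eps^{-1/2},\qquad\eps\|\hat Z-Z\|\le Ch\eps^{1/2}.
\]
Since $z$ is continuous, $\|\hat U-U\|=\|\hat e-e\|\le Ch\tn e$, and this contribution can be absorbed. Hence $\eps\tn e+\|e\|\le Ch\eps^{-1/2}$.

With \eqref{DG} and the interpolation estimates, this yields
\[
\|\tilde u-\hat U\|_{H^1}+\|\tilde u-U\|_{L^6}\le Ch\eps^{-3/2}=o(\eps^{3/2}),\qquad
\|\tilde u-\hat U\|_{L^\infty}\le Ch^{1/2}\eps^{-3/2}=o(1).
\]
The bound for $\tilde w-\hat Z$ follows. Finally, $\eps^{1/2}\bigl|\|\nabla\tilde u\|-\tn U\bigr|$ and $\eps^{-1/2}\|\tilde u^2-U^2\|$ both tend to zero, which gives the bound for the energies.
\end{proof}

\subsection{Compactness}
Let $\eps_j\to0$. By an \emph{approximating sequence} for a set $E_0$ of finite perimeter with $0<|E_0|<|\Omega|$, we mean one of the following.
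\begin{itemize}
\item[(a)] The solutions $(u_j,w_j)$ of \eqref{CH} with initial data in $H^1(\Omega)$.
\item[(b)] The solutions of either scheme \eqref{scheme} under \eqref{mesh}, with $u_j(0)=U^0$ and $(u_j,w_j,z_j)=(U^m,W^m,Z^m)$ on $((m-1)k,mk]$.
\end{itemize}
In both cases we require that $u_j(0)\to2\chi_{E_0}-1$ in $L^1$ and that the initial energies converge to $2\sigma P(E_0)$. For smooth $E_0$ one may take the usual $\tanh$ profile or its interpolant.

\begin{proposition}\label{prop:comp}
Every approximating sequence has a subsequence along which $u_j\to u=2\chi_{E(t)}-1$ in $L^2(\Omega)$ uniformly on $[0,T]$, and $w_j\rightharpoonup w$ in $L^2(\Omega\times(0,T))$. The limit has the following properties.
\begin{itemize}
\item[(L1)] $u\in C([0,T];L^2)$, $w\in L^2(0,T;H^1)$ and $E(0)=E_0$. For all $\varphi\in H^1(\Omega)$, $\frac d{dt}(u,\varphi)=-(\nabla w,\nabla\varphi)$.
\item[(L2)] There is $g\in L^1(0,T)$ with $g\ge\|\nabla w\|^2$ such that, for all $t$,
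\[
\cE(t):=2\sigma P(E_0)-\int_0^tg\,ds\ge2\sigma P(E(t)).
\]
\item[(L3)] For a.e.\ $t$ and all $Y\in C_c^1(\Omega;\mathbb R^3)$,
\[
\Bigl|\int_\Omega u\Div(wY)\,dx-2\sigma\int_{\p^*E(t)}\Div_\Gamma Y\,d\cH^2\Bigr|\le2\|\nabla Y\|_\infty\bigl(\cE(t)-2\sigma P(E(t))\bigr).
\]
\item[(L4)] For a.e.\ $t$ there is an integral varifold $\bV_t$ on $\mathbb T$ with $\|\bV_t\|\ge\cH^2\llcorner\p^*E(t)$ and $2\sigma\|\bV_t\|(\mathbb T)\le8\cE(t)$. The $L^4$ norm of its mean curvature is bounded by a nondecreasing function of $g(t)$.
\item[(L5)] For a.e.\ $t$, $(\nabla w,\nabla\varphi)=0$ for all $\varphi\in H^1(\Omega)$ that vanish near the closure of $\p^*E(t)$.
\end{itemize}
\end{proposition}
\begin{proof}
We treat case (b). Case (a) is the same with $z_j=w_j$, with $\tn\cdot$ replaced by $\|\nabla\cdot\|$, and with no averaging or reconstruction.

{\em Step 1: convergence of $u_j$.} Let $F_1=\min\{F,1\}$. Since $\sqrt{F_1}$ is Lipschitz and $\|u_j-\hat u_j\|\le Ch\eps^{-1/2}$, the energy of $\hat u_j(t)$ with potential $F_1$ is bounded uniformly in $j$ and $t$. The Modica--Mortola argument and the $L^4$ bound on $u_j$ show that every sequence $u_j(t_j)$ is precompact in $L^2$, with limits in $BV(\Omega;\{\pm1\})$. For smooth $\varphi$,\[
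|(u_j(t)-u_j(s),\varphi)|\le C_\varphi\bigl((|t-s|+k)^{1/2}+h^2\bigr).
\]
The Arzel\`a--Ascoli theorem gives uniform convergence along a subsequence.

{\em Step 2: the mean value of $z_j$.} Let $\bar z_j$ denote this mean. We claim that $|\bar z_j|\le C(1+\tn{z_j})$ for large $j$; the argument is that of \cite{Chen}. If the claim fails, the quotient of the two sides tends to infinity at some times $t_j$. By Lemma \ref{lem:rec}, we then have $\tn{z_j(t_j)}\le\eps^{-1/2}$, so the reconstructions $(\tilde u,\tilde w)$ exist.

Along a subsequence, $\tilde u$ tends to a function with values $\pm1$, which is nonconstant by conservation of mass. Choose $Y\in C_c^1(\Omega;\mathbb R^3)$ such that the limit of $\int\tilde u\Div Y$ is nonzero. The identity
\[
\int\tilde u\Div(\tilde wY)=\int\Bigl(\frac\eps2|\nabla\tilde u|^2+\frac{F(\tilde u)}\eps\Bigr)\Div Y-\eps\int\nabla\tilde u\cdot(\nabla\tilde u\cdot\nabla)Y
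\]
bounds the mean of $\tilde w$ by $C(1+\|\nabla\tilde w\|)$. This is a contradiction.

By \eqref{law} and \eqref{ZW}, the functions $\varrho_j(t):=\|z_j(t)\|+\tn{z_j(t)}$ are therefore bounded in $L^2(0,T)$. We may assume that $\hat z_j\rightharpoonup w$ in $L^2H^1$. Then $w_j\rightharpoonup w$ in $L^2L^2$. We may also assume that $\tn{z_j(t)-w_j(t)}\to0$ for a.e.\ $t$.

{\em Step 3: the equation and the energy.} If $\varphi$ is a cosine polynomial, \eqref{DG} gives
\[
a_h(w_j,\Pi_h\varphi)=-(w_j,\Delta\varphi)+O(h\tn{w_j}).
\]
Cosine polynomials are dense in $H^1(\Omega)$, so (L1) follows.

Let $g$ be the density of the absolutely continuous part of a weak-$*$ limit of $\tn{w_j}^2dt$. From $\tn{w_j}^2\ge2a_h(w_j,\Pi_h\varphi)-\|\nabla\Pi_h\varphi\|^2$ we get $g\ge\|\nabla w\|^2$. Fatou's lemma gives $g(t)\ge\liminf_j\tn{w_j(t)}^2$ for a.e.\ $t$. By \eqref{law}, $\limsup_jE_h(u_j(t))\le\cE(t)$ for every $t$.

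{\em Step 4: the varifolds.} Fix $t$ and a subsequence along which $\varrho_j(t)$ is bounded. By Lemmas \ref{lem:rec} and \ref{lem:Ton}, a further subsequence yields a varifold $\bV$ and a weak limit $w^t$ of $\hat z_j(t)$. They satisfy $2\sigma\|\bV\|(\mathbb T)\le8\cE(t)$ and $2\sigma\|\bV\|(\Omega)\le\cE(t)$. Choosing the subsequence that realizes $\liminf_j\tn{w_j(t)}$, we obtain (L4). We also obtain the inequality in (L2) for a.e.\ $t$, and then for all $t$ by lower semicontinuity.

The varifold $\bV$ is the sum of the unit density varifold of $\p^*E(t)$ and a nonnegative remainder. So Lemma \ref{lem:Ton}(ii) gives (L3) with $w^t$ in place of $w(t)$. To pass to $w$, fix $Y$. Let $d_j(t)$ be the positive part of the left side of (L3) minus the right side, with $\hat z_j(t)$ in place of $w(t)$. We have just shown that $d_j\chi_{\{\varrho_j\le R\}}\to0$ a.e., for each $R$. Also $d_j\le C(1+\varrho_j)$ is bounded in $L^2(0,T)$. Hence $d_j\to0$ in $L^1(0,T)$. As $d_j$ is a convex function of $\hat z_j$, (L3) holds for the weak limit. A countable dense set of fields $Y$ suffices.

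{\em Step 5: harmonicity.} Let $B$ be a ball and $\varphi\in C_c^\infty(B)$. On the set of times at which $u(t)$ is constant in $B\cap\Omega$, the absolutely continuous function $(u(t),\varphi)$ takes at most two values. Its derivative therefore vanishes at almost all such times. Taking countably many $B$ and $\varphi$ and a partition of unity, we obtain (L5).
\end{proof}

\section{Convergence of numerical interfaces}\label{sec6}
Let $\Gamma_t^j$ be the zero set of $u_j(t)$ in case (a), and of $\hat u_j(t)$ in case (b). The next theorem applies to every ripening flow, dilute or not.

\begin{theorem}\label{thm:conv}
Let $\bar E(t)$ be a ripening flow on $[0,T]$ with interface $\bar\Gamma_t$ and potential $\bar w$, and put $\bar u=2\chi_{\bar E}-1$. Then every approximating sequence for $\bar E(0)$ satisfies the following.
\begin{itemize}
\item[(i)] $\sup_{0\le t\le T}\|u_j(t)-\bar u(t)\|\to0$, and $w_j\rightharpoonup\bar w$ in $L^2(\Omega\times(0,T))$.
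\item[(ii)] The Hausdorff distance between $\Gamma_t^j$ and $\bar\Gamma_t$ tends to zero in measure on $(0,T)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $(u,w,g)$ be a limit given by Proposition \ref{prop:comp}. Let $t_1$ be the supremum of the times up to which
\begin{equation}\label{agree}
E(t)=\bar E(t)\qquad\text{and}\qquad\cE(t)=2\sigma P(\bar E(t)).
\end{equation}
Both sides of both equations are continuous in $t$, also at extinctions. So \eqref{agree} holds at $t_1$. Suppose that $t_1<T$. By Definition \ref{def:flow}, the droplets present at time $t_1$ move regularly on some interval $[t_1,t_1+\tau]$. We show that \eqref{agree} holds on this interval once $\tau$ is small.

{\em Step 1: the relative energy.} Let $s$ be the signed distance to $\bar\Gamma_t$, positive outside $\bar E(t)$. Choose $s_0>0$ so that $\{|s|\le2s_0\}\Subset\Omega$ is a regular tubular neighborhood. Let $x^\Gamma$ be the projection of $x$ onto $\bar\Gamma_t$, and let $\mathcal J$ be the ratio of the area elements of the level sets of $s$ at $x$ and at $x^\Gamma$.

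Take even cutoffs $\zeta,\zeta_1\in C_c^\infty(-2s_0,2s_0)$ such that $\zeta(0)=1$, $0\le\zeta\le1-cs^2$ on $(-2s_0,2s_0)$, and $\zeta_1=1$ on $[-s_0,s_0]$. With $\bar V$ the normal velocity of $\bar\Gamma_t$, define
\[
\xi=\zeta(s)\nabla s,\qquad\psi=\sigma\Div\xi,\qquad B=\zeta_1(s)\,\frac{\bar V(x^\Gamma)}{\mathcal J}\,\nabla s .
\]
Then $\psi=\bar w$ on $\bar\Gamma_t$, and $\Div B=0$ in $\{|s|<s_0\}$. Set
\[
\cR(t)=\cE(t)-(u,\psi)=\bigl(\cE(t)-2\sigma P(E(t))\bigr)+2\sigma\int_{\p^*E(t)}(1-\xi\cdot\nu)\,d\cH^2 .
\]
Both terms on the right are nonnegative, and $\cR(t_1)=0$. We will use the pointwise bound
\begin{equation}\label{coer}
|\nu-\xi|^2+(1-|\xi|^2)+\min\{s^2,1\}\le C(1-\xi\cdot\nu).
\end{equation}
By (L1), $\cR$ is absolutely continuous, and
\begin{equation}\label{dR}
\cR'=-g+(\nabla w,\nabla\psi)-(u,\p_t\psi)\le-g+C\sqrt g+C .
\end{equation}
Hence there is $\Lambda$ such that $\cR'\le0$ whenever $g>\Lambda$. It remains to consider the times at which $g\le\Lambda$.

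{\em Step 2: the interface is a graph.} We claim that, if $\tau$ is small, then for almost all such times $E(t)$ is the region enclosed by a normal graph $\Gamma_t=\{x+z(x)\nabla s(x):x\in\bar\Gamma_t\}$. Here $\|z\|_{C^1}$ can be made as small as we wish.

Indeed, let $t_n\downarrow t_1$ be times at which (L4) holds and $g(t_n)\le\Lambda$. By \eqref{agree} at $t_1$ and continuity, $E(t_n)\to\bar E(t_1)$ in $L^1$ and $\cE(t_n)\to2\sigma P(\bar E(t_1))$. By (L4) and lower semicontinuity of the perimeter, $\|\bV_{t_n}\|$ converges to the area measure, with multiplicity one, of $\bar\Gamma_{t_1}$ and its reflections.

The mean curvatures are bounded in $L^4$, and $4>2$. By Allard's theorem \cite{All}, for large $n$ the supports are $C^{1,1/2}$ surfaces that converge in $C^1$ to this limit. The function $u(t_n)$ is constant on each component of the complement of the support, and the $L^1$ convergence determines the constants. This proves the claim. We may assume that $|z|<s_0$.

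{\em Step 3: the transport terms.} Let $D_t=\p_t+B\cdot\nabla$. The function $q=D_ts$ vanishes on $\bar\Gamma_t$. So $q=O(s)$, and $\nabla q$ is a bounded multiple of $\nabla s$ up to an error $O(s)$. Moreover,
\[
\xi\cdot D_t\xi=\zeta\zeta'q=O(s^2),\qquad D_t\xi+(\nabla B)^T\xi=\zeta'q\nabla s+\zeta\nabla q,
\]
where $((\nabla B)^T\xi)_i=\sum_n\xi_n\p_iB_n$. A direct computation gives
\begin{align*}
&\p_t\xi\cdot\nu+(\Div\xi)\,B\cdot\nu-\Div_\Gamma B+\operatorname{curl}(\xi\times B)\cdot\nu\\
&\quad=(\nu-\xi)\cdot\bigl(D_t\xi+(\nabla B)^T\xi\bigr)+\xi\cdot D_t\xi+(\xi\cdot\nu-1)\Div B+(\nu-\xi)\cdot((\nu-\xi)\cdot\nabla)B .
\end{align*}
We have $(\nu-\xi)\cdot\xi=(\xi\cdot\nu-1)+(1-|\xi|^2)$. So, by \eqref{coer}, the right side is $O(1-\xi\cdot\nu)$. Multiply by $2\sigma$ and integrate over $\Gamma_t$. The curl term integrates to zero, and (L3) with $Y=B$ yields
\begin{equation}\label{transp}
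-(u,\p_t\psi)=-\bigl(u,\Div((w-\psi)B)\bigr)+O(\cR).
\end{equation}

For $\varphi\in H^1(\Omega)$, \eqref{HS} gives $(\bar u,\Div(\varphi B))=2\int_{\bar\Gamma_t}\varphi\bar V=-(\nabla\bar w,\nabla\varphi)$. Also $\Div B=0$ wherever $u\ne\bar u$. Therefore
\begin{equation}\label{flux}
-(u,\Div(\varphi B))=(\bj,\nabla\varphi),\qquad\bj:=\nabla\bar w-(u-\bar u)B .
\end{equation}
Combining \eqref{dR}, \eqref{transp}, \eqref{flux} and $g\ge\|\nabla w\|^2$, we arrive at
\begin{equation}\label{dR2}
\cR'\le-\bigl(\nabla w-\bj,\nabla(w-\psi)\bigr)+C\cR .
\end{equation}

{\em Step 4: a comparison potential.} The map $\Psi(x)=x+\zeta_1(s)z(x^\Gamma)\nabla s$ is a $C^1$ diffeomorphism of $\Omega$ that carries $\bar E(t)$ onto $E(t)$. Put
\[
\phi=\psi+(\bar w-\psi)\circ\Psi^{-1}.
\]
The function $\phi-\psi$ is Lipschitz and vanishes on $\Gamma_t$. By (L5) and truncation, $(\nabla w,\nabla(\phi-\psi))=0$. By \eqref{flux} and the divergence theorem, $(\bj,\nabla(\phi-\psi))=0$. So $\psi$ may be replaced by $\phi$ in \eqref{dR2}, and Young's inequality gives
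\[
\cR'\le\tfrac14\|\bj-\nabla\phi\|^2+C\cR .
\]

Outside the tubular neighborhood, $\bj=\nabla\phi$. Inside it, extend $\bar w^{\rm in}$ and $\bar w^{\rm out}$ across $\bar\Gamma_t$ as $C^2$ functions. On $E(t)$ we have
\[
\nabla\phi=\nabla\bar w^{\rm in}+O\bigl(|z(x^\Gamma)|+|\nabla z(x^\Gamma)|\bigr).
\]
On $E(t)\cap\bar E(t)$ we have $\bj=\nabla\bar w^{\rm in}$. On $E(t)\setminus\bar E(t)$, the jump condition in \eqref{HS} gives
\[
\bj=\nabla\bar w^{\rm out}-2B=\nabla\bar w^{\rm in}+O(|z(x^\Gamma)|).
\]
The same estimates hold on the complement of $E(t)$ with the two sides exchanged. Hence, by \eqref{coer},
\[
\|\bj-\nabla\phi\|^2\le C\|z\|_{H^1(\bar\Gamma_t)}^2\le C\cR .
\]

{\em Step 5: identification of the limit.} We have shown that $\cR'\le C\cR$ a.e.\ on $(t_1,t_1+\tau)$. So $\cR=0$ there. It follows that $\cE(t)=2\sigma P(E(t))$, and that $\p^*E(t)\subset\bar\Gamma_t$ with matching orientation. Thus $E(t)$ is a union of components of $\bar E(t)$. The two sets have the same volume, so they coincide. This contradicts the definition of $t_1$, and \eqref{agree} holds on $[0,T]$.

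By (L1), $w-\bar w$ depends only on $t$. By (L3), whose right side is now zero, $w=\bar w$. The limit is therefore unique, and (i) holds for the whole sequence.

{\em Step 6: the interfaces.} It suffices to argue along the subsequence of Proposition \ref{prop:comp}. Fix a time $t<T$ and a further subsequence along which $\varrho_j(t)\le R$. By \eqref{agree}, the varifold in Step 4 of that proposition is $\bar\Gamma_t$ together with its reflections. By Lemmas \ref{lem:Ton}(i) and \ref{lem:rec}, $\hat u_j(t)\to\bar u(t)$ locally uniformly in $\overline\Omega\setminus\bar\Gamma_t$.

Thus $\Gamma_t^j$ lies in any given neighborhood of $\bar\Gamma_t$ for large $j$. Conversely, $\hat u_j(t)$ is continuous and changes sign near every point of $\bar\Gamma_t$. So the Hausdorff distance tends to zero along this subsequence. Since $|\{t:\varrho_j(t)>R\}|\le CR^{-2}$, dominated convergence gives (ii).
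\end{proof}

We can now combine the three theorems.

\begin{corollary}\label{cor:main}
Consider the initial sets of Theorem \ref{thm:LSW}. For each of them, let $(u_j^N)_j$ be an approximating sequence, consisting either of solutions of \eqref{CH} or of solutions of \eqref{scheme}. Define
\[
v_i^{N,j}(t)=\frac12\int_{B(a_i,\ell/2)}\bigl(1+u_j^N(t)\bigr)dx,\qquad
\nu_t^{N,j}=\frac1N\sum_{i=1}^N\delta_{(a_i/L,\,v_i^{N,j}(t))}.
\]
Let $(\theta,\nu)$ be the solution of the LSW problem with parameter $\alpha$ and initial value $\nu_0$. Then, for every $T$ and every bounded Lipschitz function $\varphi$,
\[
\lim_{N\to\infty}\ \limsup_{j\to\infty}\ \sup_{0\le t\le T}\Bigl|\int\varphi\,d\nu_t^{N,j}-\int\varphi\,d\nu_t\Bigr|=0 .
\]
\end{corollary}
\begin{proof}
For large $N$, Theorem \ref{thm:HS} provides a ripening flow on $[0,T]$ whose $i$th droplet stays in $B(a_i,\ell/2)$. By Theorem \ref{thm:conv}(i), $v_i^{N,j}\to v_i$ uniformly in $t$ as $j\to\infty$. Theorem \ref{thm:LSW} completes the proof.
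\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABC} N. D. Alikakos, P. W. Bates and X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994), 165--205.
\bibitem{AF} N. D. Alikakos and G. Fusco, Ostwald ripening for dilute systems under quasistationary dynamics, Comm. Math. Phys. 238 (2003), 429--479.
\bibitem{AFK} N. D. Alikakos, G. Fusco and G. Karali, The effect of the geometry of the particle distribution in Ostwald ripening, Comm. Math. Phys. 238 (2003), 481--488.
\bibitem{All} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.
\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, J. Differential Geom. 44 (1996), 262--311.
\bibitem{ES} J. Escher and G. Simonett, Classical solutions for Hele-Shaw models with surface tension, Adv. Differential Equations 2 (1997), 619--642.
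\bibitem{FLX} X. Feng, Y. Li and Y. Xing, Analysis of mixed interior penalty discontinuous Galerkin methods for the Cahn--Hilliard equation and the Hele-Shaw flow, SIAM J. Numer. Anal. 54 (2016), 825--847.
\bibitem{FP} X. Feng and A. Prohl, Numerical analysis of the Cahn--Hilliard equation and approximation for the Hele-Shaw problem, Interfaces Free Bound. 7 (2005), 1--28.
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T. M. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation, arXiv:2404.02682.
\bibitem{FHMM} J. Fischer, S. Hensel, A. Marveggio and M. Moser, Stability of multiphase mean curvature flow beyond circular topology changes, preprint, 2024.
\bibitem{HS} S. Hensel and K. Stinson, Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow, Arch. Ration. Mech. Anal. 248 (2024), article 8.
\bibitem{KP} O. A. Karakashian and F. Pascal, A posteriori error estimates for a discontinuous Galerkin approximation of second-order elliptic problems, SIAM J. Numer. Anal. 41 (2003), 2374--2399.
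\bibitem{LS} I. M. Lifshitz and V. V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, J. Phys. Chem. Solids 19 (1961), 35--50.
\bibitem{MN} C. Makridakis and R. H. Nochetto, Elliptic reconstruction and a posteriori error estimates for parabolic problems, SIAM J. Numer. Anal. 41 (2003), 1585--1594.
\bibitem{N99} B. Niethammer, Derivation of the LSW-theory for Ostwald ripening by homogenization methods, Arch. Ration. Mech. Anal. 147 (1999), 119--178.
\bibitem{NO} B. Niethammer and F. Otto, Ostwald ripening: the screening length revisited, Calc. Var. Partial Differential Equations 13 (2001), 33--68.
\bibitem{NP} B. Niethammer and R. L. Pego, On the initial-value problem in the Lifshitz--Slyozov--Wagner theory of Ostwald ripening, SIAM J. Math. Anal. 31 (2000), 467--485.
\bibitem{NV} B. Niethammer and J. J. L. Vel\'azquez, Homogenization in coarsening systems I: deterministic case, Math. Models Methods Appl. Sci. 14 (2004), 1211--1233.
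\bibitem{Pego} R. L. Pego, Front migration in the nonlinear Cahn--Hilliard equation, Proc. Roy. Soc. London Ser. A 422 (1989), 261--278.
\bibitem{Riv} B. Rivi\`ere, Discontinuous Galerkin Methods for Solving Elliptic and Parabolic Equations, SIAM, 2008.
\bibitem{RT} M. R\"oger and Y. Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, Calc. Var. Partial Differential Equations 32 (2008), 111--136.
\bibitem{Sch} R. Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, J. Differential Geom. 58 (2001), 371--420.
\bibitem{Stoth} B. Stoth, Convergence of the Cahn--Hilliard equation to the Mullins--Sekerka problem in spherical symmetry, J. Differential Equations 125 (1996), 154--183.
\bibitem{Ton} Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 487--510.
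\bibitem{Wag} C. Wagner, Theorie der Alterung von Niederschl\"agen durch Uml\"osen, Z. Elektrochem. 65 (1961), 581--591.
\bibitem{WL} S. Wu and Y. Li, Analysis of the Morley element for the Cahn--Hilliard equation and the Hele-Shaw flow, ESAIM Math. Model. Numer. Anal. 54 (2020), 1025--1052.
\bibitem{Zie} W. P. Ziemer, Weakly Differentiable Functions, Springer, 1989.
\end{thebibliography}

\end{document}
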